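\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}

\title[Density of Lee-Yang zeros]{The density of Lee-Yang zeros at and below the critical temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Lee-Yang zeros of the Ising model on $\Z^d$, $d\geq2$, have a limiting density at every temperature at or below the critical one. This was anticipated by Lee and Yang in 1952 and was known only at very low temperature. For $\beta>\beta_c(d)$, the density is infinitely differentiable and lies between $m^*/\pi$ and $1/(\pi m^*)$, where $m^*$ is the spontaneous magnetization, and every gap between consecutive zeros in a box is of the order of the inverse volume. The main tool is a new inequality for arbitrary ferromagnetic pair interactions, which compares the magnetization in a complex external field with the magnetization in the real part of that field.
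\end{abstract}

\maketitle

\section{Introduction and main results}

In this paper, we establish the existence of a limiting density for the zeros of the Ising partition function, at and below the critical temperature and in every dimension $d\geq2$. This density is the central object in the theory of phase transitions of Yang and Lee \cite{YL52,LY52}, where the free energy and the spontaneous magnetization are both expressed through it.

Fix $d\geq2$ and $\beta>0$. For finite $\Lambda\subset\Z^d$ and $h\in\mathbb{C}$, the partition function with free boundary conditions is
\begin{equation}
Z_{\Lambda,\beta,h}:=\sum_{\sigma\in\{-1,+1\}^\Lambda}\exp\Big[\beta\sum_{uv}\sigma_u\sigma_v+h\sum_{u\in\Lambda}\sigma_u\Big],
\end{equation}
where $uv$ runs over the nearest-neighbor edges inside $\Lambda$. By the Lee-Yang theorem \cite{LY52}, its zeros can be written as $\pm i\alpha_j(\Lambda,\beta)$ with $0<\alpha_1\leq\alpha_2\leq\dots$. They repeat with period $i\pi$, and there are $|\Lambda|$ of them in each period. Let $B_n:=[-n,n]^d\cap\Z^d$ and $\T:=\mathbb{R}/\pi\Z$, and let $f_\beta(h):=\lim_n|B_n|^{-1}\ln Z_{B_n,\beta,h}$ be the \textbf{free energy}. The existence of this limit implies that the empirical distribution of $\alpha_1(B_n,\beta),\dots,\alpha_{|B_n|}(B_n,\beta)$ converges weakly to a probability measure $\mu_\beta$ on $\T$. We call it the \textbf{Lee-Yang measure}. It is characterized by
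\begin{equation}\label{eq:herglotz}
f_\beta'(h)=\int_\T\coth(h-i\theta)\,\mu_\beta(d\theta),\quad\forall h>0.
\end{equation}
We write $m^*(\beta):=\lim_{h\downarrow0}f'_\beta(h)$ for the \textbf{spontaneous magnetization}, and $\beta_c=\beta_c(d)$ for the critical inverse temperature. Thus $m^*(\beta)>0$ for $\beta>\beta_c$ and $m^*(\beta)=0$ for $\beta<\beta_c$.

Jiang and Newman \cite{JN24} identified the thermodynamic limit of the first zero $\alpha_1$; see \cite{BCS26} for its near-critical behavior when $d=2$. They pointed out that the behavior of the other zeros was open, and in particular that the conjectured density of $\mu_\beta$ had been shown to exist only for very large $\beta$, in \cite{BBCKK04}. Numerical approximations of the density go back to \cite{KG71}. Its existence is not a general feature of ferromagnets: the limiting measure is absolutely continuous on the diamond hierarchical lattice \cite{BLR17}, but not on the Cayley tree \cite{CHJR19}. Our main result is the following.

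\begin{theorem}\label{thm:main}
Let $d\geq2$. For every $\beta\geq\beta_c$, the Lee-Yang measure $\mu_\beta$ is absolutely continuous. More precisely:
\begin{enumerate}[(a)]
\item If $\beta>\beta_c$, then $\mu_\beta$ has a density $g_\beta\in C^\infty(\T)$. It satisfies $\pi g_\beta(0)=m^*(\beta)$ and
\begin{equation}\label{eq:mainbounds}
m^*(\beta)\leq\pi g_\beta(\theta)\leq\frac{1}{m^*(\beta)},\quad\forall\theta\in\T.
\end{equation}
\item There is $\kappa=\kappa(d)>0$ such that for every $\beta\leq\beta_c$, $\mu_\beta$ has a density $g_\beta$ on the arc $\{\theta\in\T:\beta+\kappa\sin^2\theta>\beta_c\}$, and almost everywhere on this arc
\begin{equation}\label{eq:critbounds}
m^*(\beta+\kappa\sin^2\theta)\leq\pi g_\beta(\theta)\leq\frac{1}{m^*(\beta+\kappa\sin^2\theta)}.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
In part (a), $C^\infty$ cannot be replaced by real analytic. If $g_\beta$ were analytic near $0$, then by \eqref{eq:herglotz} the free energy would continue analytically from $h>0$ through $h=0$. Isakov \cite{Isa84} showed that this fails for large $\beta$.
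\end{remark}

Theorem \ref{thm:main} rests on an inequality which holds on every graph. Let $G=(V,E)$ be a finite graph with couplings $J_{uv}>0$ for $uv\in E$, and $J_{uv}=0$ otherwise. For a field $\bh\in\mathbb{C}^V$, give $\sigma\in\{-1,+1\}^V$ the weight
\[
\exp\Big[\sum_{uv\in E}J_{uv}\sigma_u\sigma_v+\sum_{v\in V}h_v\sigma_v\Big].
\]
Let $Z(\bh)$ be the total weight, and let $Z_o^\pm(\bh)$ be the weight of $\{\sigma_o=\pm1\}$. We define
\begin{equation}\label{eq:R}
R_o(\bh):=\frac{Z_o^-(\bh)}{Z_o^+(\bh)},\quad\text{so that}\quad\langle\sigma_o\rangle_\bh=\frac{1-R_o(\bh)}{1+R_o(\bh)}.
\end{equation}
If $G$ is not connected, these ratios are computed in the component of $o$.

\begin{theorem}\label{thm:ineq}
Suppose that $0\leq a_v\leq\Re h_v$ for all $v\in V$. Then for each $o\in V$,
\begin{equation}\label{eq:ineq}
|R_o(\bh)|\leq R_o(\ba).
\end{equation}
In particular, if $\langle\sigma_o\rangle_\ba>0$, then
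\begin{equation}\label{eq:disk}
\langle\sigma_o\rangle_\ba\leq\Re\langle\sigma_o\rangle_\bh\leq|\langle\sigma_o\rangle_\bh|\leq\frac{1}{\langle\sigma_o\rangle_\ba}.
\end{equation}
\end{theorem}

\begin{remark}
The case $\ba=\mathbf{0}$ of \eqref{eq:ineq} is the Lee-Yang theorem. Ding, Song and Sun \cite{DSS23} (see also \cite{ABBD26,Ho26}) proved that real fields of arbitrary sign weaken the influence of a nonnegative field. Theorem \ref{thm:ineq} says that imaginary fields strengthen it. We do not use their inequality, but our double induction is organized like theirs.
\end{remark}

Theorem \ref{thm:ineq} also controls every individual zero. The next corollary is a quantitative form of the simplicity of the zeros, which is due to Nishimori and Griffiths \cite{NG83}.

\begin{corollary}\label{cor:gaps}
Let $\Lambda$ be finite and connected, let $o\in\Lambda$, and put $\alpha_0:=-\alpha_1$. Then for all $\beta>0$ and $j\geq0$,
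\begin{equation}\label{eq:gaps}
\frac{\pi}{\sum_{x\in\Lambda}\langle\sigma_o\sigma_x\rangle^{-1}}\leq\alpha_{j+1}(\Lambda,\beta)-\alpha_j(\Lambda,\beta)\leq\frac{\pi}{\sum_{x\in\Lambda}\langle\sigma_o\sigma_x\rangle},
\end{equation}
where the correlations are those of the free measure on $\Lambda$ at $h=0$. For $\beta>\beta_c$, there are $c,C\in(0,\infty)$ depending only on $\beta$ and $d$ such that
\begin{equation}\label{eq:gapsbox}
\frac{c}{|B_n|}\leq\alpha_{j+1}(B_n,\beta)-\alpha_j(B_n,\beta)\leq\frac{C}{|B_n|},\quad\forall n\geq1,\ j\geq0.
\end{equation}
\end{corollary}

We do not settle the conjecture for $\beta<\beta_c$. There, Theorem \ref{thm:main}(b) gives a density only on an arc, which is empty unless $\beta>\beta_c-\kappa$, and it says nothing about the Yang-Lee edge. At $\beta_c$, we do not prove that the density is continuous, and we do not expect \eqref{eq:critbounds} to be sharp as $\theta\to0$.

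The proofs are in the next section. Their common ingredient is an identity (Lemma \ref{lem:step}) which writes a model with complex fields as a convex combination of two simpler ones, with the coefficients of the real random-cluster model. Theorem \ref{thm:ineq} follows from it by induction. For the smoothness of $g_\beta$, we combine it with the coarse graining of Pisztora \cite{Pis96} and Bodineau \cite{Bod05}. For $\beta\leq\beta_c$, we show that a uniform imaginary field acts as an enhancement in the sense of Aizenman and Grimmett \cite{AG91}.

\section{Proof of the main results}

\subsection{The comparison inequality}

We call a field $\bh$ \textbf{admissible} if $\Re h_v\geq0$ for all $v$. To \textbf{pin} a set $\Gamma\subset V$ means to fix its spins to be $+1$. Equivalently, we delete $\Gamma$ and add $\sum_{v\in\Gamma}J_{uv}$ to each remaining $h_u$. For $o\notin\Gamma$, we write $R_o^\Gamma(\bh)$ for the ratio \eqref{eq:R} after pinning $\Gamma$, and $R_o^v:=R_o^{\{v\}}$. For a nonnegative real field, the GKS inequalities (see \cite{FV18}) show that $R_o$ decreases when couplings or fields are increased and when spins are pinned.

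Our first lemma is classical \cite{LY52}. It shows that all these ratios are well defined.

\begin{lemma}\label{lem:LY}
Let $G$ be connected and $\bh$ admissible. Then:
\begin{enumerate}[(i)]
\item the weight of $\{\sigma\equiv+1\text{ on }\Gamma\}$ is nonzero for every nonempty $\Gamma\subset V$;
\item $|R_o(\bh)|\leq1$ for every $o\in V$;
\item $Z(\bh)\neq0$ if $\Re h_v>0$ for some $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $|V|$. After $\Gamma$ is pinned, each remaining component has a vertex whose field has positive real part. So (i) follows from (iii) for smaller graphs. By (i), $R_o$ is a rational function of the variables $z_v=e^{-2h_v}$ with no pole in the closed unit polydisk; here $z_v=0$ corresponds to pinning $v$. When all $|z_v|=1$, spin-flip symmetry gives $Z_o^-=\overline{Z_o^+}$, and the maximum principle yields (ii). Since $R_v$ is proportional to $z_v$, (ii) improves to $|R_v(\bh)|\leq e^{-2\Re h_v}$. As $Z=Z_v^+(1+R_v)$, we obtain (iii).
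\end{proof}

\begin{lemma}\label{lem:step}
Let $\bh$ be admissible and $v\neq o$. Suppose that $0\leq b\leq\Re h_v$ and $|R_v^o(\bh)|\leq r$, and put
\begin{equation}\label{eq:q}
q:=\frac{1-e^{-2b}}{1+r}.
\end{equation}
Then there is a field $\bh'$, equal to $\bh$ away from $v$, such that $\Re h'_v\geq\Re h_v-b$ and
\begin{equation}\label{eq:step}
R_o(\bh)=qR_o^v(\bh)+(1-q)R_o(\bh').
\end{equation}
If $\bh$ is real and $r=R_v^o(\bh)$, one can take $h'_v=h_v-b$.
\end{lemma}

\begin{proof}
If $v$ is not in the component of $o$, the three ratios coincide for any choice of $h_v'$. So we may assume that $G$ is connected. Let $Z^{st}$ be the weight of $\{\sigma_o=s,\sigma_v=t\}$, and put
\[
\zeta:=Z^{+-}/Z^{++}=R_v^o(\bh),\qquad\lambda:=1-q(1+\zeta).
\]
Then $|\lambda|\geq1-q(1+r)=e^{-2b}$, and $\lambda=e^{-2b}$ if $\zeta=r$. Define $h'_v:=h_v+\frac12\ln\lambda$. Up to a common factor, this multiplies by $\lambda$ the weight of each configuration with $\sigma_v=+1$. Since $Z_o^+=(1+\zeta)Z^{++}$,
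\[
R_o(\bh')=\frac{\lambda Z^{-+}+Z^{--}}{\lambda Z^{++}+Z^{+-}}=\frac{Z_o^--q(1+\zeta)Z^{-+}}{(1-q)Z_o^+}=\frac{R_o(\bh)-qR_o^v(\bh)}{1-q}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ineq}]
We use induction on $|V|$ and, for fixed $|V|$, on the number of vertices $v\neq o$ with $a_v>0$. If there is no such vertex, then $R_o(\ba)=e^{-2a_o}$, and \eqref{eq:ineq} follows from Lemma \ref{lem:LY}.

Otherwise, fix such a vertex $v$. Pinning $o$ or $v$ removes a vertex, so the induction hypothesis gives
\[
|R_v^o(\bh)|\leq r:=R_v^o(\ba),\qquad|R_o^v(\bh)|\leq R_o^v(\ba).
\]
Apply Lemma \ref{lem:step} with this $r$ and with $b=a_v$, both to $\bh$ and to $\ba$. We obtain fields $\bh'$ and $\ba'$ with $a'_v=0$ and $\Re\bh'\geq\ba'$, so that $|R_o(\bh')|\leq R_o(\ba')$ by induction. The coefficient $q\in[0,1)$ is the same in both applications. Hence
\[
|R_o(\bh)|\leq qR_o^v(\ba)+(1-q)R_o(\ba')=R_o(\ba).
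\]
Finally, $R\mapsto(1-R)/(1+R)$ maps the disk $|R|\leq R_o(\ba)$ onto the disk with diameter $[\langle\sigma_o\rangle_\ba,1/\langle\sigma_o\rangle_\ba]$. This gives \eqref{eq:disk}.
\end{proof}

We now return to $\Z^d$. For a box $\Lambda\ni0$, let $n_\Lambda(x)$ be the number of neighbors of $x$ outside $\Lambda$. Let $m_\Lambda(h)$ be the magnetization at the origin with plus boundary conditions, that is, $\langle\sigma_0\rangle$ on $\Lambda$ in the field $h+\beta n_\Lambda$.

\begin{proposition}\label{prop:limit}
As $\Lambda\uparrow\Z^d$ along boxes, $\pi^{-1}\Re m_\Lambda(i\theta)\,d\theta$ converges weakly to $\mu_\beta$. If $\beta>\beta_c$, then
\begin{equation}\label{eq:finitebounds}
m^*(\beta)\leq\Re m_\Lambda(h)\leq1/m^*(\beta)\quad\text{whenever }\Re h\geq0.
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:LY}, $m_\Lambda$ is a holomorphic function of $z=e^{-2h}$ near the closed unit disk. It has nonnegative real part on the disk and equals $1$ at $z=0$. So $\pi^{-1}\Re m_\Lambda(i\theta)\,d\theta$ is a probability measure on $\T$, and the Schwarz integral formula gives
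\[
m_\Lambda(h)=\frac1\pi\int_\T\coth(h-i\theta)\Re m_\Lambda(i\theta)\,d\theta,\quad\forall h>0.
\]
The left side converges to $f'_\beta(h)$; see Chapter 3 of \cite{FV18}. By \eqref{eq:herglotz}, every subsequential limit of the measures equals $\mu_\beta$. For \eqref{eq:finitebounds}, apply \eqref{eq:disk} with $\ba=\beta n_\Lambda$ and use $m_\Lambda(0)\geq m^*(\beta)$.
\end{proof}

Proposition \ref{prop:limit} already shows that for $\beta>\beta_c$, $\mu_\beta$ has a density satisfying \eqref{eq:mainbounds} almost everywhere.

We will use the FK-Ising (random-cluster) measure at inverse temperature $\beta$, whose edge parameter is $1-e^{-2\beta}$; see \cite{Gri06}. A translate of $B_L$ is \textbf{good} if the configuration inside it has a cluster which meets all its faces and contains all its open paths of $\ell^\infty$-diameter at least $L$. If two good blocks differ by a shift of length $L$ along an axis, their crossing clusters intersect. For every $\beta>\beta_c$, the FK-Ising measures $\phi^\xi_{B_{2L}}$ with boundary conditions $\xi$ satisfy
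\begin{equation}\label{eq:good}
\lim_{L\to\infty}\inf_\xi\phi^\xi_{B_{2L}}(B_L\text{ is good})=1.
\end{equation}
For $d\geq3$ this is the combination of \cite{Pis96} and \cite{Bod05}, as recorded in Section 3.1 of \cite{DGR20}. For $d=2$, see \cite{CM04}. By \cite{LSS97}, it follows that for large $L$ the good blocks $Lz+B_L$, $z\in\Z^d$, dominate a Bernoulli site percolation with parameter as close to $1$ as we wish. Here we only consider those $z$ for which $Lz+B_{2L}$ lies in the domain.

\begin{proof}[Proof of Corollary \ref{cor:gaps}]
By Lemma \ref{lem:LY}, $Z_o^+$ does not vanish at the uniform field $i\theta$. Let $\Theta(\theta)$ be its continuous argument, with $\Theta(0)=0$. Then
\[
Z_{\Lambda,\beta,i\theta}=2|Z_o^+|\cos\Theta(\theta),\qquad\Theta'(\theta)=\sum_{x\in\Lambda}\Re\langle\sigma_x\mid\sigma_o=+1\rangle_{i\theta}.
\]
At $\theta=0$, the term indexed by $x$ equals $\langle\sigma_o\sigma_x\rangle$. By \eqref{eq:disk} for the model with $o$ pinned, it lies between $\langle\sigma_o\sigma_x\rangle$ and $\langle\sigma_o\sigma_x\rangle^{-1}$ for every $\theta$. Thus $\Theta'>0$, the zeros are simple, and $\Theta(\alpha_j)=(j-\frac12)\pi$. The mean value theorem gives \eqref{eq:gaps}.

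For \eqref{eq:gapsbox}, it suffices that $\langle\sigma_0\sigma_x\rangle$ be bounded below uniformly in $n$ and $x\in B_n$. This is a standard consequence of \eqref{eq:good}. Indeed, for large $L$, a Peierls argument shows that the blocks nearest to $0$ and to $x$ are joined by a chain of good blocks with probability at least $1/2$. Opening a bounded number of further edges then connects $0$ to $x$.
\end{proof}

\subsection{Smoothness of the density}

In this subsection we fix $\beta>\beta_c$, and $\delta>0$ such that $\beta':=\beta-\delta>\beta_c$. Constants may depend on $\beta$ and $d$. We will show that $m_{B_n}$ converges rapidly, uniformly up to the imaginary axis. For exponential mixing at $h=0$, proved by other methods, see \cite{DGR20}.

The next lemma lets us pin a whole set with a probability that does not depend on its size. It is close in spirit to the way analyticity is used to obtain clustering in \cite{LP68}.

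\begin{lemma}\label{lem:pin}
Let $\bh$ be admissible, $o\notin\Gamma$, and $\Re h_x\geq\delta$ for all $x\in\Gamma$. There is a probability measure $\nu$ on $\T$ such that
\[
R_o(\bh)=(\tanh\delta)R_o^\Gamma(\bh)+(1-\tanh\delta)\int_\T R_o\big(\bh+(it-\delta)1_\Gamma\big)\,\nu(dt).
\]
\end{lemma}

\begin{proof}
Let $\Phi(w)$ be the value of $R_o$ when $e^{-2h_x}$ is multiplied by $w$ for each $x\in\Gamma$. By Lemma \ref{lem:LY}, $\Phi$ is holomorphic near the disk $|w|\leq e^{2\delta}$. So $\Phi(1)$ is an average of $\Phi$ over the boundary circle with respect to a Poisson kernel. This kernel is at least $\tanh\delta$ times the uniform probability measure, and the uniform average is $\Phi(0)=R_o^\Gamma(\bh)$.
\end{proof}

Let $Q$ be a box with $B_n\subset Q\subset B_{n+1}$. Put $\ell:=\lceil\sqrt n\rceil$, fix an integer $k\in[0,n-\ell]$, and let
\[
T:=\{x\in Q:k<x_d<k+\ell\}.
\]
Join each $x\in T$ to a ghost vertex $\g$ by $n_Q(x)$ edges, and let $\phi_T$ be the FK-Ising measure at $\beta'$ on the resulting graph. Let $\cC$ be the cluster of $\g$, and let $\cC_K$ be the set of vertices of $T$ within graph distance $K$ of $\cC$. We write $\mathcal{E}$ for the event that $\cC_K$ meets every path in $Q$ from $\{x_d=k\}$ to $\{x_d=k+\ell\}$.

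\begin{lemma}\label{lem:surface}
There is $K$ such that $\phi_T(\mathcal{E})\geq1/2$ for all large $n$ and all $Q$ and $k$ as above.
\end{lemma}

\begin{proof}
Consider the free FK-Ising measure at $\beta'$ on the wider slab $[-4n,4n]^{d-1}\times(k,k+\ell)$. Identify the edges leaving $T$ with the ghost edges. Then $\phi_T$ dominates the restriction of this measure to the edges meeting $T$. Since $\mathcal{E}$ is increasing, we may work in the wider slab.

Let $\be_1,\dots,\be_d$ be the unit vectors. For $z=(x,j)\in\Z^{d-1}\times\Z$, put $\mathbf{B}_z:=k\be_d+Lz+B_L$. We consider the sites with $\|x\|_\infty\leq2n/L$ and $4\leq j\leq\ell/L-4$, and call $z$ open if $\mathbf{B}_{z'}$ is good whenever $\|z'-z\|_\infty\leq1$. By \eqref{eq:good} and \cite{LSS97}, we can fix $L$ so that the open sites dominate a Bernoulli percolation with parameter larger than $1-(2d)^{-2}$.

For such a percolation on $\Z^d$, Theorem 1 of \cite{DDGHS10} gives a random height function on $\Z^{d-1}$ whose graph is open, whose values at neighboring points differ by at most $1$, and whose one-point distributions have a common exponential tail. We apply this and a union bound. With probability at least $1-Cn^{d-1}e^{-c\ell}$, there is such a function $F$ on $\{\|x\|_\infty\leq2n/L\}$ with values in $[4,\ell/L-4]$.

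In that case, the crossing clusters of the blocks $\mathbf{B}_{(x,F(x))}$ are all connected, and some of them lie outside $Q$. Hence every vertex of $T$ in one of these blocks belongs to $\cC_K$, with $K=2dL$. To a vertex $u\in Q$, assign $(x,j)=\lfloor(u-k\be_d)/L\rfloor$, coordinate by coordinate. Along a path, $j-F(x)$ changes by at most $1$ at each step. It is negative when $u_d=k$ and positive when $u_d=k+\ell$. So every path between these two levels meets one of the blocks, and $\mathcal{E}$ occurs.
\end{proof}

\begin{proposition}\label{prop:mixing}
There are $c,C\in(0,\infty)$ such that
\[
|m_{B_{n+1}}(h)-m_{B_n}(h)|\leq Ce^{-c\sqrt n}\quad\text{whenever }n\geq1\text{ and }\Re h\geq0.
\]
\end{proposition}

\begin{proof}
By Theorem \ref{thm:ineq}, in both boxes $|R_0|\leq r^*:=(1-m^*(\beta))/(1+m^*(\beta))<1$. So it suffices to bound the difference of the ratios $R_0$ for large $n$. We pass from $B_{n+1}$ to $B_n$ by pinning the $2d$ faces one at a time. By symmetry, it is enough to consider a box $Q$ as above whose top face is at $x_d=n+1$, and to bound the effect of pinning this face.

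A \textbf{system of level $k$} consists of a set $U$ with $\{x\in Q:x_d\leq k\}\subset U\subset Q$, and an admissible field on $U$ which equals $h+\beta n_Q(x)$ whenever $x_d<k$. Its couplings are all equal to $\beta$. Let $D_k$ be the diameter of the set of values taken by $R_0$ on systems of level $k$. Then $D_0\leq2$, $D_k$ is nonincreasing, and the two systems to be compared have level $n$. The proposition therefore follows once we show that
\begin{equation}\label{eq:contraction}
D_{k+\ell}\leq\Big(1-\frac12\tanh^K\delta\Big)D_k,\quad\forall k\in[0,n-\ell].
\end{equation}
Starting from a system of level $k+\ell$, we will construct a random system of level $k$, by two kinds of steps which preserve the expected value of $R_0$.

\emph{Exploring the cluster.} We reveal $\cC$ under $\phi_T$ one edge at a time. Let $A\subset T$ be the set of vertices found so far to be connected to $\g$. For $x\in T\setminus A$, let $a_x$ be $\beta'$ times the number of unrevealed edges from $x$ to $A\cup\{\g\}$. We keep the vertices of $A$ pinned, and we keep the current field $\bh$ admissible with
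\begin{equation}\label{eq:reserve}
\Re h_x\geq a_x+\delta\quad\text{for every }x\in T\setminus A\text{ adjacent to }A\cup\{\g\}.
\end{equation}
This holds initially, when $A=\emptyset$.

Choose, by a fixed rule, an unrevealed edge from $A\cup\{\g\}$ to some $v\in T\setminus A$. Let $r$ be the ratio $R_v$ for the real model on $T\setminus A$ with coupling $\beta'$ and field $\ba$. By the Edwards-Sokal coupling, the conditional probability that the chosen edge is open is
\[
(1-e^{-2\beta'})\,\mathbb{P}(\sigma_v=+1)=\frac{1-e^{-2\beta'}}{1+r},
\]
where $\mathbb{P}$ refers to that real model. By Theorem \ref{thm:ineq} and the GKS inequalities, the current complex system satisfies $|R_v^0(\bh)|\leq r$. So Lemma \ref{lem:step} applies with $b=\beta'$, and its coefficient $q$ is exactly this conditional probability. If the edge is open, we pin $v$. If it is closed, we replace $\bh$ by $\bh'$. Either way \eqref{eq:reserve} is preserved, since pinning adds $\beta=\beta'+\delta$ to the field at each neighbor. We stop when $\cC$ has been found.

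\emph{Thickening the cluster.} Let $\Gamma_j$ be the set of vertices of $T$ at distance exactly $j$ from $\cC$. The real part of the field is at least $\delta$ on $\Gamma_1$ by \eqref{eq:reserve}, and on $\Gamma_j$ once $\Gamma_{j-1}$ is pinned. For $j=1,\dots,K$ in turn, we use Lemma \ref{lem:pin}. With probability $\tanh\delta$, we pin $\Gamma_j$ and go on. Otherwise, we change the field on $\Gamma_j$ as in that lemma and stop.

The final system always has level $k$. We say that the construction succeeds if $\mathcal{E}$ occurs and all of $\Gamma_1,\dots,\Gamma_K$ are pinned. This has probability $p:=\phi_T(\mathcal{E})\tanh^K\delta$, whatever the initial system. On success, the pinned part of $T$ is $\cC_K$. It contains every vertex whose field was changed other than by the pinning of a neighbor. The component of the origin then lies in $\{x_d<k+\ell\}$, and both this component and the field on it are determined by $\cC$.

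Consequently, the initial value of $R_0$ is the sum of two terms. The first does not depend on the initial system. The second is $1-p$ times an average of values of $R_0$ on systems of level $k$. Together with Lemma \ref{lem:surface}, this proves \eqref{eq:contraction}.
\end{proof}

\begin{proposition}\label{prop:smooth}
For every $k\geq0$, the functions $\theta\mapsto m_{B_n}(i\theta)$ converge in $C^k(\T)$.
\end{proposition}

\begin{proof}
Consider $B_n$ with plus boundary conditions and field $i\theta$. For $A\subset B_n$, the complex expectation of $1[\sigma\equiv+1\text{ on }A]$ is a product of $|A|$ factors $1/(1+R)$, where each $R$ is a ratio \eqref{eq:R} with some additional spins pinned. By Theorem \ref{thm:ineq} and the GKS inequalities, $|R|\leq r^*$. So the moments of the spins of any fixed order are bounded uniformly in $n$ and $\theta$, and so are the Ursell functions. The $k$-th derivative of $m_{B_n}$ is a sum of $|B_n|^k$ Ursell functions, and is therefore at most $C_k|B_n|^k$ in modulus.

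Let $u_n(\theta):=m_{B_{n+1}}(i\theta)-m_{B_n}(i\theta)$. The Landau-Kolmogorov inequality and Proposition~\ref{prop:mixing} give
\[
\|u_n^{(k)}\|_\infty\leq C_k'\|u_n\|_\infty^{1/2}\|u_n^{(2k)}\|_\infty^{1/2}\leq C_k''n^{dk}e^{-c\sqrt n/2},
\]
which is summable in $n$.
\end{proof}

\subsection{The critical temperature and its neighborhood}

In this subsection $\beta\in[\beta_c/2,2\beta_c]$ and $\epsilon\in[0,1]$, and constants depend only on $d$. We tile $\Z^d$ by \textbf{cells}, the translates of $\{0,\dots,4\}^d$ by $5\Z^d$. A cell $I$ has a center $v_I$, a \textbf{core} $I^\circ:=v_I+B_1$, and a \textbf{shell} $I\setminus I^\circ$. The origin lies in a shell. To \textbf{strengthen} $I$ means to raise the coupling of its central edge $\{v_I,v_I+\be_1\}$ from $\beta$ to $\beta+\epsilon$.

Let $\Lambda\ni0$ be a box which is a union of cells. Let $M(\beta,\epsilon)$ be the magnetization at the origin of $\Lambda$, with plus boundary conditions, zero field, and all cells strengthened. We will compare $m_\Lambda(i\theta)$ with $M(\beta,\epsilon)$, and $M(\beta,\epsilon)$ with the spontaneous magnetization at a lower temperature.

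Both comparisons use a standard representation of truncated correlations. Consider a real model whose nonnegative fields are written as couplings to a ghost $\g$. Take two independent copies $\sigma,\sigma'$, and set $s_x:=(\sigma_x,\sigma'_x)$ and $s_\g:=(1,1)$. An edge $xy$ with coupling $J$ has weight
\[
e^{Js_x\cdot s_y}=e^{-2J1[s_x=\pm s_y]}+2\sinh(2J)1[s_x=s_y].
\]
We call the edge closed or open according to which of the two terms is selected, and write $\bP$ for the joint law of spins and edges. Then $s$ is constant on open clusters, and $\bP$ is invariant under changing the sign of $s$ on any cluster not containing $\g$. We write $o\Rightarrow x$ if $\sigma_o\neq\sigma'_o$ and $o$ is joined to $x$ by open edges. The covariance $\langle\sigma_o;\sigma_x\sigma_y\rangle$ is half the expectation of $(\sigma_o-\sigma'_o)(\sigma_x\sigma_y-\sigma'_x\sigma'_y)$. Averaging over the sign changes gives
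\begin{equation}\label{eq:cov}
\langle\sigma_o;\sigma_x\sigma_y\rangle=2\bP(o\Rightarrow x,\ y\leftrightarrow\g)+2\bP(o\Rightarrow y,\ x\leftrightarrow\g).
\end{equation}
For $y=\g$, this reads $\langle\sigma_o;\sigma_x\rangle=2\bP(o\Rightarrow x)$.

The measure $\bP$ has finite energy in the following sense. Suppose that we change the spins in a set of bounded size and the states of the edges meeting it, where these edges have bounded couplings. The probability of the configuration then decreases by at most a bounded factor, provided that open edges join equal spins and that newly opened edges have coupling at least $\beta_c/2$.

The first comparison is a strict monotonicity statement of a familiar type \cite{AG91,BGK93}.

\begin{proposition}\label{prop:real}
There is $C_1\in(0,\infty)$ such that $\partial_\beta M\leq C_1\partial_\epsilon M$.
\end{proposition}

\begin{proof}
Regard each edge leaving $\Lambda$ as an edge to $\g$. Then $\partial_\beta M$ is the sum of $\langle\sigma_0;\sigma_x\sigma_y\rangle$ over all edges $xy$, and $\partial_\epsilon M$ is the same sum over central edges. Fix an edge $xy$, and let $W$ be the union of the cells of $\Lambda$ which contain $x$ or $y$.

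Suppose that $0\Rightarrow x$ and $y\leftrightarrow\g$. Follow open paths from $0$ and from $\g$ until their first vertices $u'$ and $u''$ in $W$. These paths lie in different clusters, so they are disjoint. If $y=\g$, we take instead as the second path a ghost edge at some $u''\in W\setminus\{u'\}$. The box $W$ is $2$-connected. By Menger's theorem, it contains two disjoint paths from $\{u',u''\}$ to the two endpoints of a central edge.

Open the four paths, close all other edges meeting $W$, and adjust the spins in $W$ accordingly. The result belongs to one of the two events in \eqref{eq:cov} for that central edge. By finite energy, $\langle\sigma_0;\sigma_x\sigma_y\rangle$ is at most a constant times the covariance for the central edge. Each central edge is used by a bounded number of edges $xy$.
\end{proof}

The second comparison improves Theorem \ref{thm:ineq} when the imaginary field is uniform.

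\begin{proposition}\label{prop:enhance}
There is $c_1\in(0,1]$ such that, if $0\leq\epsilon\leq c_1\sin^2\theta$, then
\[
M(\beta,\epsilon)\leq\Re m_\Lambda(i\theta)\leq1/M(\beta,\epsilon).
\]
\end{proposition}

\begin{proof}
A \textbf{state} $X=(U,\ba,o,\cS)$ consists of a finite set $U\subset\Z^d$, a field $\ba\geq0$ on $U$, a root $o\in U$, and a set $\cS$ of cells. Each $I\in\cS$ is required to satisfy two conditions:
\begin{enumerate}[(i)]
\item $o\notin I^\circ$, and for $x\in I\cap U$, $a_x$ is at most $\beta$ times the number of neighbors of $x$ outside $U$.
\item Either $I\subset U$, and we call $I$ \textbf{intact}; or $I\setminus U$ is a single vertex $u_I$ of the shell and $a_x\geq\beta$ for all neighbors $x\in I$ of $u_I$, and we call $I$ \textbf{entered}.
\end{enumerate}
Note that $a_{v_I}=0$ for $I\in\cS$. Let $\Psi(X)$ be the ratio $R_o$ for the real model on $U$ with field $\ba$ and with the cells of $\cS$ strengthened. A complex field $\bh$ on $U$ \textbf{fits} $X$ if $\Re\bh\geq\ba$ and $h_{v_I}=i\theta$ for all $I\in\cS$. Complex fields will always be used with the constant coupling $\beta$. We claim that
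\begin{equation}\label{eq:claim}
|R_o(\bh)|\leq\Psi(X)\quad\text{whenever }\bh\text{ fits }X.
\end{equation}
The proposition follows as \eqref{eq:disk} did, by taking $U=\Lambda$, $\ba=\beta n_\Lambda$, $o=0$, $\bh=\ba+i\theta$, and all the cells of $\Lambda$ for $\cS$.

We prove \eqref{eq:claim} by induction on $|U|+|\cS|$ and then on the number of vertices $x\neq o$ with $a_x>0$. The basic step is as follows. Let $v\in U\setminus\{o\}$ lie outside the cores of the cells of $\cS$. Define $X^v$ by pinning $v$, define $X_v$ by setting $a_v$ to $0$, and define $X_v^o$ by pinning $o$ and moving the root to $v$. Suppose that these three are states for which \eqref{eq:claim} holds. Apply Lemma \ref{lem:step} with $b=a_v$ and $r=\Psi(X_v^o)\leq1$, both to $\bh$ and to the real model. The complex fields that arise fit the corresponding states, so
\[
|R_o(\bh)|\leq q|R_o^v(\bh)|+(1-q)\Psi(X_v),\qquad\Psi(X)=q\Psi(X^v)+(1-q)\Psi(X_v).
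\]
Subtracting, we get
\begin{equation}\label{eq:deficit}
\Psi(X)-|R_o(\bh)|\geq\frac{1-e^{-2a_v}}{2}\big(\Psi(X^v)-|R_o^v(\bh)|\big)\geq0.
\end{equation}

\emph{Case 1: every cell of $\cS$ is intact.} If $a_x=0$ for all $x\neq o$, then $\Psi(X)=e^{-2a_o}$ and Lemma \ref{lem:LY} applies. Otherwise, choose $v\neq o$ with $a_v>0$. By (i), $v$ is not in the core of a cell of $\cS$. Pinning $v$ or $o$ turns at most one intact cell into an entered one. So $X^v$, $X_v$ and $X_v^o$ are states covered by the induction hypothesis, and \eqref{eq:deficit} gives the claim.

\emph{Case 2: some cell of $\cS$ is entered.} If $o$ lies in an entered cell, let $I$ be that cell. Otherwise, let $I$ be any entered cell. Let $Y$ be the state obtained by removing $I$ from $\cS$, let $\bP$ refer to the real model of $Y$, and put
\[
\rho:=\bP(o\Rightarrow x\text{ for some }x\in I).
\]
We will show that the gain from the imaginary field at $v_I$ pays for the strengthening of $I$.

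If $\tau$ is a product of spins, adding $t\tau$ to the exponent of the real model increases $\langle\sigma_o\rangle$ by $\langle\sigma_o;\tau\rangle\tanh t/(1+\langle\tau\rangle\tanh t)$. By \eqref{eq:R}, for $t\geq0$ the resulting decrease of $R_o$ lies in the interval
\begin{equation}\label{eq:response}
\Big[\tfrac14\langle\sigma_o;\tau\rangle\tanh t,\ 2t\langle\sigma_o;\tau\rangle\Big].
\end{equation}
Applied to the central edge of $I$ and combined with \eqref{eq:cov}, this gives
\begin{equation}\label{eq:loss}
\Psi(Y)-\Psi(X)\leq4\epsilon\rho.
\end{equation}

There is a vertex $u'\in U$ in the shell of $I$ such that, with probability at least $5^{-d}\rho$, we have $o\Rightarrow u'$ through an open path which meets $I$ only at $u'$. If $o\in I$, we take $u'=o$. The shell is $2$-connected. By Menger's theorem, for one of the choices $\be=\pm\be_1$, it contains disjoint paths $\gamma$ from $u_I$ to $v_I-2\be$ and $\gamma'$ from $u'$ to $v_I+2\be$. Put
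\[
u:=v_I+\be,\qquad\Gamma:=(\gamma\setminus\{u_I\})\cup(I^\circ\setminus\{v_I,u\}).
\]
Then $o\notin\Gamma$, and $\Gamma\cup\{u_I\}$ is connected.

Starting from $Y$, pin the vertices of $\Gamma$ one at a time, each one adjacent to $u_I$ or to an earlier one. Each has real field at least $\beta$ when its turn comes. By the choice of $I$, the root does not lie in another entered cell. So all the auxiliary quadruples in the basic step are states, and they are covered by the induction hypothesis because $I$ has been removed from $\cS$. Let $Y^\Gamma$ be the final state. Iterating \eqref{eq:deficit}, we obtain
\begin{equation}\label{eq:gain1}
\Psi(Y)-|R_o(\bh)|\geq c\big(\Psi(Y^\Gamma)-|R_o^\Gamma(\bh)|\big).
\end{equation}

After $\Gamma$ is pinned, $u$ is the only remaining neighbor of $v_I$. The field at $v_I$ is $(2d-1)\beta+i\theta$ in the complex model, and $(2d-1)\beta$ in the real one. Summing over the spin at $v_I$ removes this vertex and adds $\xi(\theta)$, respectively $\xi(0)$, to the field at $u$, where
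\[
e^{2\xi(\theta)}=\frac{\cosh(2d\beta+i\theta)}{\cosh((2d-2)\beta+i\theta)},\qquad e^{4\Re\xi(\theta)}=\frac{\cosh^2(2d\beta)-\sin^2\theta}{\cosh^2((2d-2)\beta)-\sin^2\theta}.
\]
Hence $\Re\xi(\theta)\geq\xi(0)+c_2\sin^2\theta$ for some $c_2\in(0,1]$. Apply the induction hypothesis to the system without $v_I$. It shows that $|R_o^\Gamma(\bh)|$ is at most the value of $\Psi$ for $Y^\Gamma$ with the field at $u$ raised by $c_2\sin^2\theta$. By \eqref{eq:response},
\begin{equation}\label{eq:gain2}
\Psi(Y^\Gamma)-|R_o^\Gamma(\bh)|\geq c\sin^2\theta\,\langle\sigma_o;\sigma_u\rangle_{Y^\Gamma}.
\end{equation}

To bound this covariance, take a configuration with an open path from $o$ to $u'$ as above. Keep that path, open $\gamma'$ and the edge from $v_I+2\be$ to $u$, and close all other edges meeting $I$. Then set $s=s_o$ on $\gamma'\cup\{u\}$ and $s=(1,1)$ on $\Gamma$. The fields in $I$ are bounded by (i), so finite energy applies. Since the model of $Y^\Gamma$ is that of $Y$ conditioned on plus spins in $\Gamma$, the argument for \eqref{eq:cov} gives
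\begin{equation}\label{eq:gain3}
\langle\sigma_o;\sigma_u\rangle_{Y^\Gamma}\geq2\bP\big(o\Rightarrow u,\ s\equiv(1,1)\text{ on }\Gamma\big)\geq c\rho.
\end{equation}
Combining \eqref{eq:gain1}, \eqref{eq:gain2} and \eqref{eq:gain3}, we get $\Psi(Y)-|R_o(\bh)|\geq c_3\rho\sin^2\theta$, where $c_3>0$ depends only on $d$. With $c_1:=\min(1,c_3/4)$, this and \eqref{eq:loss} prove \eqref{eq:claim}.
\end{proof}

It remains to put the pieces together.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\beta>\beta_c$. By Propositions \ref{prop:limit} and \ref{prop:smooth},
\[
g_\beta(\theta):=\pi^{-1}\lim_{n\to\infty}\Re m_{B_n}(i\theta)
\]
is a $C^\infty$ density for $\mu_\beta$, and it satisfies \eqref{eq:mainbounds}. Moreover, $\pi g_\beta(0)=\lim_nm_{B_n}(0)=m^*(\beta)$. This proves (a).

For (b), put $\kappa:=\min(c_1/C_1,\beta_c/2)$. The arc is empty if $\beta<\beta_c/2$, so let $\beta\in[\beta_c/2,\beta_c]$. Take $\epsilon:=C_1\kappa\sin^2\theta$. By Proposition \ref{prop:real}, $t\mapsto M(\beta+t/C_1,\epsilon-t)$ is nonincreasing on $[0,\epsilon]$. Therefore
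\[
M(\beta,\epsilon)\geq M(\beta+\kappa\sin^2\theta,0)\geq m^*(\beta+\kappa\sin^2\theta).
\]
By Proposition \ref{prop:enhance}, $\Re m_\Lambda(i\theta)$ obeys the two bounds in \eqref{eq:critbounds}, for every $\theta$ in the arc and every box $\Lambda\ni0$ which is a union of cells. We integrate against nonnegative continuous functions with compact support in the arc, and let $\Lambda\uparrow\Z^d$. Proposition \ref{prop:limit} then gives (b).

Finally, let $\beta=\beta_c$. The arc in (b) is then $\T\setminus\{0\}$. Taking real parts in \eqref{eq:herglotz} gives $\mu_\beta(\{0\})\coth h\leq f'_\beta(h)\leq1$ for all $h>0$, so there is no atom at $0$. Hence $\mu_{\beta_c}$ is absolutely continuous on all of $\T$.
\end{proof}

\end{document}
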